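\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\sw}{\mathfrak{sl}}
\newcommand{\A}{\mathsf A}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\vv}{\mathbf v}
\newcommand{\ii}{\mathsf i}
\newcommand{\jj}{\mathsf j}
\newcommand{\la}{\lambda}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\IC}{\operatorname{IC}}

\begin{document}

\title[$(q,t)$--characters of quantum affinizations]{The
$(q,t)$--characters of representations of quantum affinizations and
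moduli of framed quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Kazhdan--Lusztig algorithm for the $q$--characters of all
irreducible modules with rational highest $\ell$--weight over the
(shifted) quantum affinization of an arbitrary symmetrizable Kac--Moody
algebra. The parameter $q$ may be a root of unity. As an application,
we extend Hernandez's algorithm for integrable modules beyond finite
type, in particular to quantum toroidal algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a symmetrizable Kac--Moody algebra and $U_q\widehat\g$ its
quantum affinization. For finite-dimensional $\g$ this is the quantum
affine algebra, and Frenkel and Reshetikhin \cite{FR} attached a
$q$--character to each of its finite-dimensional modules. Their main
theorem says that the resulting map $\chi_q$ is an injective ring
homomorphism, compatible with restriction to subdiagrams. Frenkel and
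Mukhin \cite{FM} found its image. These results do not tell us which
element of the image belongs to a given irreducible module.

In types $ADE$ that question was answered by Nakajima \cite{Na}, also
at roots of unity. He deformed the $q$--characters by a parameter $t$
and showed that the irreducible ones are obtained from the fundamental
ones by a Kazhdan--Lusztig algorithm. Hernandez \cite{H1} formulated
the algorithm in all finite types and conjectured that it gives the
right answer. The conjecture was proved in type $B$ by Fujita,
Hernandez, Oh and Oya \cite{FHOO}, and in type $C$ by Fujita and Qin
\cite{FQ}. Negu\c t \cite{Ne2} reduced it to a statement on a Jantzen
filtration. It has recently been proved in all finite types by Tang (we
rely on the account in \cite[\S1.8]{CSX}) and by Chen, Su and Xu
\cite{CSX}. These theorems concern finite-dimensional modules and
finite-dimensional $\g$. Outside types $ADE$ they assume that $q$ is
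not a root of unity.

The theory of $q$--characters has a much wider range. The algebra $\g$
may be infinite-dimensional \cite{H2,H3}, and the highest
$\ell$--weight may be any tuple of rational functions
\cite{HJ,MY,FT,H4}. Extensions of the Kazhdan--Lusztig theory in these
two directions are anticipated in the introduction of \cite{FHOO}. Two
other descriptions of irreducible $q$--characters are known there.
Negu\c t \cite{Ne1} expresses each coefficient as the rank of a residue
pairing. For certain Cartan matrices, Coulomb branches express the
$q$--characters through canonical bases of an unfolded symmetric
algebra; see \cite{KTWWY,NW,VV2} and the account of Nakajima's work in
\cite{FHOO}.

In this paper we prove a Kazhdan--Lusztig theorem in the whole of this
range. Let $\g$ be any symmetrizable Kac--Moody algebra, let $q$ be any
number with $q_i^2\neq1$ for all $i$, and let $\psi$ be any rational
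$\ell$--weight. We define a $t$--analog $L_t(\psi)$ of the
$q$--character of the irreducible module $L(\psi)$. We show that the
series $L_t(\psi)$ multiply and restrict with non-negative structure
constants. We also show that all of them are obtained by the
Kazhdan--Lusztig algorithm from the prefundamental ones, of which there
is one for each node of the Dynkin diagram up to a spectral shift
(Theorem \ref{main}).

We then return to integrable modules, with $q$ not a root of unity.
Theorem \ref{int} proves the triangularity in Hernandez's algorithm for
a class of Cartan matrices that contains all finite and all affine
ones. Suppose further that for every $i\neq j$ one of $c_{ij},c_{ji}$
is $0$ or $-1$; among the finite and affine types this excludes only
$A_1^{(1)}$. Then every $\chi_q(L(\psi))$, integrable or not, is
computed recursively from the Cartan matrix alone. In finite type
Theorem \ref{int} is the known result recalled above, with a new proof.
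For other Cartan matrices, and at roots of unity, the prefundamental
series remain an input of the algorithm. Each of their coefficients is
given by a finite computation in linear algebra, but we prove no
recursion for them.

Let us say where the ingredients come from. The residue description of
$L(\psi)$ and its refinement by degree are due to Negu\c t
\cite{Ne1,Ne2}. Its translation into moduli of cyclic representations
of a quiver and their flags appears in finite type in \cite{CSX}.
Transversal slices and hyperbolic restriction are used as in
\cite{Na,VV1}. Our standard characters are modeled on the standard
modules of Hernandez and Zhang \cite{HZ} and on Qin's triangular bases
\cite{Q}. The proof in \cite{CSX} takes vanishing cycles of a potential
and relies on a contraction of its critical locus. We use no potential.
Instead we apply to every complex one invariant, the multiplicity of
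the skyscraper sheaf at the origin, and observe that the summands
coming from oriented cycles of the quiver contribute nothing to it.
This is why the argument works for all $\g$, $q$ and $\psi$.

Sect.~2 fixes the notation. In Sect.~3 we define the
$(q,t)$--characters, state the main theorem and treat the
specialization $t=1$. Sect.~4 contains the geometry and the proof of
the theorem. Integrable modules and examples are the subject of
Sect.~5.

\section{Background}

\subsection{Root data}
Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$, where $I$ is a
finite ordered set. Choose positive integers $d_i$ such that
$b_{ij}=d_ic_{ij}$ is symmetric. Let $\alpha_i$ be the simple roots and
$Q_+$ the monoid they generate. We fix $q\in\C^\times$, put
$q_i=q^{d_i}$, and assume that $q_i^2\neq1$ for all $i$. We write
$\N=\{0,1,2,\ldots\}$.

\subsection{Quantum affinizations}
We need only two of Drinfeld's relations. By a \emph{module} we mean a
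space $V=\bigoplus_{\beta\in Q_+}V[\beta]$ with operators $x^\pm_{i,n}$
($i\in I$, $n\in\Z$) of degree $\mp\alpha_i$ and commuting operators
$\phi^\pm_{i,n}$ of degree $0$. We require that
$\phi_i^\pm(y)=\sum_n\phi^\pm_{i,n}y^{-n}$ be a power series in
$y^{-1}$ for the sign $+$ and a Laurent series in $y$ for the sign $-$,
and that for both signs $\epsilon$
\begin{align}
\phi_i^\epsilon(y)\bigl(yx^\pm_{j,n}-q^{\pm b_{ij}}x^\pm_{j,n+1}\bigr)
&=\bigl(q^{\pm b_{ij}}yx^\pm_{j,n}-x^\pm_{j,n+1}\bigr)\phi_i^\epsilon(y),
\label{R1}\\
[x^+_{i,n},x^-_{j,m}]&=\delta_{ij}\,
\frac{\phi^+_{i,n+m}-\phi^-_{i,n+m}}{q_i-q_i^{-1}}.\label{R2}
\end{align}
Submodules are understood to be graded.

An \emph{$\ell$--weight} is a tuple $\psi=(\psi_i(y))_{i\in I}$ of
rational functions that are regular and non-zero at $y=\infty$. A
module has highest $\ell$--weight $\psi$ if it is generated by a line
$V[0]$ on which $\phi_i^+(y)$ and $\phi_i^-(y)$ act by the expansions
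of $\psi_i$ at $\infty$ and at $0$.

\begin{lem}\label{unique}
Up to isomorphism there is at most one irreducible module of highest
$\ell$--weight $\psi$.
\end{lem}

\begin{proof}
Let $V,V'$ be two such modules, with highest vectors $e,e'$. By
\eqref{R1} and \eqref{R2}, the submodule of $V\oplus V'$ generated by
$(e,e')$ is spanned by the monomials in the $x^-_{i,n}$ applied to
$(e,e')$. Its part of degree $0$ is therefore a line, and it contains
neither summand. It maps onto both summands, so it is the graph of an
isomorphism.
\end{proof}

We denote this module by $L(\psi)$; it is constructed in Proposition
\ref{alg}. By the lemma, any irreducible module of highest
$\ell$--weight $\psi$ over the quantum affinization \cite{H3,MY} or its
shifted version \cite{FT,H4} coincides with $L(\psi)$, whatever further
relations are imposed. At a root of unity we are dealing with the
specialization without divided powers.

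Let $\Psi_{i,a}$ and $Y_{i,a}$ ($a\in\C^\times$) be the $\ell$--weights
whose $i$th components are $1-a/y$ and $(q_iy-a)/(y-q_ia)$, the other
components being $1$. Define $A_{j,a}$ by
$$
(A_{j,a})_i(y)=\frac{q^{b_{ij}}y-a}{y-q^{b_{ij}}a}.
$$
The modules $L(\Psi_{i,a}^{-1})$ are the (negative) prefundamental
modules of \cite{HJ,H4}.

\subsection{The spectral quiver}
Let $\Gamma$ be the quiver with vertex set $\Gamma_0=I\times\C^\times$
and one arrow $(j,a)\to(i,aq^{-b_{ij}})$ for all $i,j\in I$ and
$a\in\C^\times$ (cf.~\cite{HL}). It has no loops, because $q_i^2\ne1$.
A \emph{content} is a finitely supported function
$\nu:\Gamma_0\to\N$. We identify a vertex with its indicator function
and put
$$
|\nu|=\sum_v\nu_v,\qquad \nu\cdot\nu'=\sum_v\nu_v\nu'_v,\qquad
e(\nu,\nu')=\sum_{v\to v'}\nu_v\nu'_{v'}.
$$
For $v=(i,a)$ let $u_v(\psi)$ be the order of vanishing of $\psi_i$ at
$a$. With $A^{-\nu}=\prod_vA_v^{-\nu_v}$ we have
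\begin{equation}\label{uA}
u_v(A^{-\nu})=e(v,\nu)-e(\nu,v).
\end{equation}

The $A_v$ need not be multiplicatively independent, so we introduce
independent symbols $\A_v$. A \emph{monomial} is an expression
$\xi=\psi\A^{-\nu}$, and its $\ell$--weight is $\bar\xi=\psi A^{-\nu}$.
A \emph{series below $\xi$} is a formal sum
$\sum_\nu c_\nu\,\xi\A^{-\nu}$ with $c_\nu\in\Z[t^{\pm1}]$. It is
\emph{bar-invariant} if each $c_\nu$ is fixed by $t\mapsto t^{-1}$. We
multiply series by the associative rule
$\xi*\xi'=t^{\langle\xi,\xi'\rangle}\xi\xi'$, where
\begin{equation}\label{form}
\langle\psi\A^{-\nu},\psi'\A^{-\nu'}\rangle
=\nu\cdot u(\psi')-\nu'\cdot u(\psi)+e(\nu,\nu')-e(\nu',\nu).
\end{equation}
In finite type this is the product of \cite{H1}, normalized so that
leading coefficients stay equal to $1$. By \eqref{uA},
\begin{equation}\label{shift}
\langle\xi\A^{-\nu},\xi'\A^{-\nu'}\rangle=\langle\xi,\xi'\rangle+
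\langle\bar\xi\A^{-\nu},\bar\xi'\A^{-\nu'}\rangle .
\end{equation}
Whenever a series $f(\psi)$ below $\psi$ has been defined for
$\ell$--weights, $f(\xi)$ will denote $f(\bar\xi)$ with the prefactor
$\bar\xi$ replaced by $\xi$.

\section{Definition of $(q,t)$--characters}

\subsection{Residues}\label{resid}
A \emph{word} of content $\nu$ is a sequence of vertices
$\vv=(v_1,\ldots,v_N)$ with sum $\nu$. Attach a variable $z_k$ to the
$k$th letter. Let $R_\nu$ be the ring of polynomials that are symmetric
in the variables attached to each vertex, and let $\operatorname{Sym}$
be the sum over the corresponding permutations. Different words only
number the variables differently. For $h\in\C[z_1,\ldots,z_N]$,
$F\in R_\nu$ and $u=u(\psi)$ set
\begin{align}
[\vv,h]&=\operatorname{Sym}\Bigl(h\prod_{l<k}
(z_k-z_l)^{e(v_k,v_l)-\delta_{v_k,v_l}}\Bigr)\in R_\nu,\label{word}\\
I_{\vv,h}(F)&=\Res_{z_1=0}\cdots\Res_{z_N=0}\;hF\prod_kz_k^{u_{v_k}}
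\prod_{l<k}(z_k-z_l)^{\delta_{v_k,v_l}-e(v_l,v_k)}.\label{test}
\end{align}
In \eqref{test} we expand in powers of $z_l/z_k$ for $l<k$.

Let $J_\nu$ be the span of all $[\vv,h]$, and $K_\nu$ the common kernel
of all $I_{\vv,h}$. Both are homogeneous ideals of $R_\nu$. The
functional \eqref{test} sees only one homogeneous component of $hF$, so
$K_\nu$ contains all polynomials of large degree. It vanishes unless
every letter either is a pole of $\psi$ or receives an arrow from an
earlier letter. Hence for each $N$ there are only finitely many $\nu$
with $|\nu|=N$ and $K_\nu\neq R_\nu$.

\begin{definition}
The \emph{$(q,t)$--character} of $L(\psi)$ is the series
$L_t(\psi)=\sum_\nu\la_\nu(\psi)\,\psi\A^{-\nu}$, where
$$
\la_\nu(\psi)=\sum_{d\geq0}\dim\bigl(J_\nu/(J_\nu\cap K_\nu)\bigr)_d\;
t^{\,2d+u\cdot\nu+\nu\cdot\nu-e(\nu,\nu)} .
$$
For $\Sigma\subset\Gamma_0$, let $L_t^\Sigma(\psi)$ be the sum of the
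terms with $\nu$ supported on $\Sigma$.
\end{definition}

This follows the definition given in \cite{Ne2} for finite-dimensional
modules. Note that $\la_0=1$, and that $\la_\nu(\psi)$ depends only on
the restriction of $u(\psi)$ to the support of $\nu$. In particular,
for a subset $I'\subset I$ and $\Sigma=I'\times\C^\times$, the series
$L_t^\Sigma(\psi)$ is, up to its prefactor, a $(q,t)$--character for
the subdiagram $I'$.

\subsection{The main theorem}
Any $\ell$--weight can be written as $\psi=\psi^+\psi^-$, where
$\psi^+$ has no poles in $\C^\times$ and
$\psi^-=\Psi_{v_1}^{-1}\cdots\Psi_{v_n}^{-1}$.

\begin{thm}\label{main}
Let $\g$ be a symmetrizable Kac--Moody algebra, let $q_i^2\neq1$ for
all $i$, and let $\psi,\psi'$ be $\ell$--weights.

\smallskip
\noindent{\rm(1)} The series $L_t(\psi)$ is bar-invariant, has
coefficients in $\N[t^{\pm1}]$, and specializes at $t=1$ to the
$q$--character of $L(\psi)$.

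\smallskip
\noindent{\rm(2)} There are $n_\mu\in\N[t^{\pm1}]$, with $n_0=1$, such
that
$$
L_t(\psi)*L_t(\psi')=\sum_\mu n_\mu\,L_t(\psi\psi'\A^{-\mu}).
$$

\noindent{\rm(3)} For every $\Sigma\subset\Gamma_0$ there are
$r_\mu\in\N[t^{\pm1}]$ such that
$L_t(\psi)=\sum_\mu r_\mu\,L_t^\Sigma(\psi\A^{-\mu})$.

\smallskip
\noindent{\rm(4)} For every factorization $\psi=\psi^+\psi^-$ as above,
we have $L_t(\psi^+)=\psi^+$,
$L_t(\psi^-)=L_t(\Psi_{v_1}^{-1})*\cdots*L_t(\Psi_{v_n}^{-1})$, and
$$
\psi^+*L_t(\psi^-)=L_t(\psi)+\sum_{\mu\neq0}P_\mu\,L_t(\psi\A^{-\mu}),
\qquad P_\mu\in t^{-1}\N[t^{-1}].
$$
\end{thm}

Parts (2) and (3) are the $t$--analogs of the multiplicativity and the
restriction property in \cite[Theorem 3]{FR}. Part (4) determines the
irreducible characters. To see this, take the factorization with $n$
minimal and put
$$
E_t(\psi)=\psi^+*L_t(\Psi_{v_1}^{-1})*\cdots*L_t(\Psi_{v_n}^{-1}).
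$$

\begin{cor}\label{KL}
$L_t(\psi)$ is the only bar-invariant series in
$$
E_t(\psi)+\sum_{\mu\neq0}t^{-1}\Z[t^{-1}]\,E_t(\psi\A^{-\mu}).
$$
Thus every $\chi_q(L(\psi))$ is computed recursively from the $|I|$
series $L_t(\Psi_{i,1}^{-1})$.
\end{cor}

\begin{proof}
Inverting the unitriangular system in (4) shows that $L_t(\psi)$ lies
in this set. In the difference of two bar-invariant elements of the
set, a coefficient with $|\mu|$ minimal is bar-invariant and lies in
$t^{-1}\Z[t^{-1}]$, so it is zero. Finally, rescaling all spectral
parameters is an automorphism of $\Gamma$.
\end{proof}

\subsection{The specialization $t=1$}
The next statement is Negu\c t's formula \cite{Ne1}. We include a proof
that covers all $q$ and $\psi$ allowed here.

\begin{prop}\label{alg}
The module $L(\psi)$ exists. It is a direct sum of subspaces
$L(\psi)_\nu$ of dimension $\la_\nu(\psi)|_{t=1}$, on which the series
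$\phi_i^\pm(y)$ have the single generalized eigenvalue
$\psi A^{-\nu}$. If $\nu\ne0$, then $L(\psi)_\nu$ is spanned by images
of the spaces $L(\psi)_{\nu-v}$.
\end{prop}

\begin{proof}
Let $\zeta_{ij}(y,y')$ be equal to $y-q^{b_{ij}}y'$ for $i<j$, to its
negative for $i>j$, and to $(y-q_i^2y')/(y-y')$ for $i=j$. Then
\begin{equation}\label{ratio}
\zeta_{ij}(y,y')/\zeta_{ji}(y',y)=(A_{j,y'}^{-1})_i(y).
\end{equation}
For a letter $v_k=(i_k,a_k)$ put $y_k=a_ke^{z_k}$. As a function of the
$z$'s, $\zeta_{i_ki_l}(y_k,y_l)$ is an invertible power series times
$(z_k-z_l)^{e(v_k,v_l)-\delta_{v_k,v_l}}$.

Let $\widehat R_\nu$ be the completion of $R_\nu$. For $v=(i,a)$ define
operators on $\bigoplus_\nu\widehat R_\nu$ by
\begin{align*}
\phi_i(y)F&=\psi_i(y)\prod_k(A_{i_k,y_k}^{-1})_i(y)\cdot F,\\
x^-_{v,n}F&=\sum_{k:\,v_k=v}y_k^n\,F(\ldots,\widehat{y_k},\ldots)
\prod_{l\neq k}\zeta_{ii_l}(y_k,y_l),\\
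x^+_{v,n}F&=\frac1{q_i-q_i^{-1}}\Res_{y=a}\,
\frac{y^{n-1}\psi_i(y)\,F(y_1,y_2,\ldots,y)}
{\prod_l\zeta_{i_li}(y_l,y)}\,dy .
\end{align*}
The second operator adds $v$ to the content. The third removes $v$, and
is zero if $\nu_v=0$. We expand in the $z_l$ before taking the residue.

These operators satisfy \eqref{R1}, because inserting a variable
multiplies $\phi_i(y)$ by the corresponding factor $A^{-1}$. Next
consider $x^+_{v,n}x^-_{v',m}F$, which is a sum over the position $k$
of the inserted variable. In a term with $y_k\neq y$ the factor
$\zeta(y_k,y)$ cancels, and these terms add up to
$x^-_{v',m}x^+_{v,n}F$. The term with $y_k=y$ is present only for
$v=v'$. By \eqref{ratio} we obtain
\begin{equation}\label{local}
[x^+_{v,n},x^-_{v',m}]=\frac{\delta_{v,v'}}{q_i-q_i^{-1}}
\Res_{y=a}\,y^{n+m-1}\phi_i(y)\,dy .
\end{equation}

Up to a non-zero constant, $x^-_{v_N,n_N}\cdots x^-_{v_1,n_1}1$ equals
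$[\vv,h]$ with $h=h_0\prod_ke^{n_kz_k}$. Here $h_0$ is an invertible
series that does not depend on the $n_k$. In the same way
$x^+_{v_1,n_1}\cdots x^+_{v_N,n_N}$ is the functional $I_{\vv,h}$ on
$\widehat R_\nu$, with another $h_0$. As the $n_k$ vary, these $h$ span
a dense subspace of $\C[[z_1,\ldots,z_N]]$.

It follows that the common kernel of all raising monomials of content
$\nu$ is the closure $\widehat K_\nu$ of $K_\nu$. The sum of the ideals
$\widehat K_\nu$ is stable under $\phi_i(y)$ and $x^+_{v,n}$. By
\eqref{local} it is also stable under $x^-_{v,n}$. So all the operators
act on $\bigoplus_\nu R_\nu/K_\nu$. The lowering monomials applied to
$1$ span the subspace $V=\bigoplus_\nu V_\nu$, where
$V_\nu=J_\nu/(J_\nu\cap K_\nu)$. It is stable under $\phi_i(y)$ since
$J_\nu$ is an ideal, and under $x^+_{v,n}$ by \eqref{local}.

For each value of $|\nu|$ only finitely many $V_\nu$ are non-zero.
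Hence the sums $x^\pm_{i,n}=\sum_ax^\pm_{(i,a),n}$ are well defined on
$V$. On $V_\nu$ the operator $\phi_i(y)$ is a rational function of $y$,
equal to $(\psi A^{-\nu})_i$ plus a nilpotent operator. Let
$\phi_i^\pm(y)$ be its two expansions. Summing \eqref{local} over
$a\in\C^\times$ gives \eqref{R2} by the residue theorem.

On a fixed vector, $a^{-n}x^\pm_{(i,a),n}$ depends polynomially on $n$.
Therefore $x^\pm_{(i,a),n}$ acts on that vector as a linear combination
of the $x^\pm_{i,m}$, and every submodule is stable under all
$x^\pm_{v,n}$. A non-zero vector of $V[\beta]$ has a non-zero component
in some $V_\nu$. A suitable raising monomial of content $\nu$ takes
this component to a non-zero multiple of $1$ and kills the other
components. So $V$ is irreducible, and $V=L(\psi)$.
\end{proof}

\section{The structure of $(q,t)$--characters}

\subsection{Framed representations}
Choose contents $w,w'$ with $w'-w=u(\psi)$, and $\Gamma_0$--graded
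spaces $W,W',V$ of dimensions $w,w',\nu$. Let $\mathbf E_\nu(w,w')$ be
the space of triples $(B,\ii,\jj)$, where $B$ is a representation of
$\Gamma$ on $V$, and $\ii:W\to V$, $\jj:V\to W'$ are graded maps. A
triple is the same thing as a representation of the quiver obtained by
adding a vertex $\infty$ of dimension $1$, with $w_v$ arrows
$\infty\to v$ and $w'_v$ arrows $v\to\infty$. We call it \emph{cyclic}
if $\ii(W)$ generates $V$ under $B$.

Let $G_\nu=\prod_vGL(V_v)$. We use the following standard facts
\cite{K,LP,ER}. The cyclic triples are the semistable points for the
character $\prod_v\det_v$. Their quotient $\HH_\nu$ is empty or a
smooth irreducible variety of dimension
$$
D_\nu=(w+w')\cdot\nu+e(\nu,\nu)-\nu\cdot\nu .
$$
It has a projective map $\pi$ to $X_\nu=\mathbf E_\nu/\!/G_\nu$. The
points of $X_\nu$ are the semisimple triples. Its coordinate ring is
generated by the traces of $B$ along cycles and by the matrix entries
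of the maps $\jj B\cdots B\ii$. Rescaling $B$ and $\jj$ contracts
$X_\nu$ to the origin $0$. The fiber $\HH^0_\nu=\pi^{-1}(0)$ consists
of the cyclic triples with $B$ nilpotent and $\jj=0$. We put
$\K_\nu=R\pi_*\C[D_\nu]$.

Let $\K$ be a constructible complex on a variety with a marked point
$0$, and let $\delta_0$ be the skyscraper sheaf at $0$. Using
Jordan--H\"older multiplicities of perverse sheaves, define
$$
[\K]_0=\sum_k\,[\,{}^p\!H^k(\K):\delta_0\,]\;t^k\in\N[t^{\pm1}].
$$
This invariant is additive on direct sums, and
\begin{equation}\label{mult}
[\K\boxtimes\K']_0=[\K]_0\,[\K']_0,\qquad[\sigma_*\K]_0=[\K]_0
\end{equation}
for any finite map $\sigma$ with $\sigma^{-1}(0)=\{0\}$. Indeed, both
operations are exact for the perverse $t$--structure. An exterior
product of simple perverse sheaves is simple. The image of a simple
perverse sheaf under $\sigma_*$ is a sum of simple ones with support of
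the same dimension.

Direct sum maps between the varieties $X_\nu$ commute with the
contractions, and only $(0,0)$ is sent to $0$. They are therefore
finite, and \eqref{mult} applies to them.

\subsection{The multiplicity of the origin}
Sending the variables to the Chern roots of the tautological bundles
defines a map $R_\nu\to H^*(\HH_\nu)$. We call its image the
\emph{tautological classes}.

\begin{prop}\label{geom}
We have $[\K_\nu]_0=\la_\nu(\psi)$. The image of the intersection map
$H_*(\HH_\nu^0)\to H^*(\HH_\nu)\to H^*(\HH_\nu^0)$ consists of
tautological classes.
\end{prop}

\begin{proof}
The intersection map is the natural map from the costalk of $\K_\nu$ at
$0$ to its stalk. By the decomposition theorem \cite{BBD}, $\K_\nu$ is
a sum of shifted simple perverse sheaves. A simple perverse sheaf other
than $\delta_0$ has its costalk in positive degrees and its stalk in
negative degrees. So $[\K_\nu]_0$ is the graded dimension of the image,
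with cohomological degrees lowered by $D_\nu$.

For a word $\vv$, let $Z_\vv$ be the variety of chains of surjections
$V=V^N\to\cdots\to V^0=0$ of cyclic triples with $\jj=0$, in which the
kernel of $V^k\to V^{k-1}$ is a line at the vertex $v_k$. Let $z_k$ be
the first Chern class of this line. Given $V^{k-1}$ and $v=v_k$, the
choice of $V^k$ amounts to the choice of a hyperplane in the kernel of
the surjection
$$
W_v\oplus\bigoplus_{v'\to v}V^{k-1}_{v'}\longrightarrow V^{k-1}_v,
$$
and the $k$th line is the quotient by that hyperplane. Thus $Z_\vv$ is
a tower of projective bundles, and the $z_k$ generate its cohomology.
Put $\kappa=\prod_kz_k^{w'_{v_k}}\in R_\nu$. The projective bundle
formula gives
\begin{equation}\label{integral}
\int_{Z_\vv}h\,\kappa F=I_{\vv,h}(F).
\end{equation}

On the other hand, consider the bundle over $\HH_\nu$ of graded flags
of type $\vv$ in $V$. The variety $Z_\vv$ is cut out in it
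transversally by the conditions that $\jj=0$ and that $B$ preserves the
flag. The Euler class of these equations is
$\pm\kappa\prod_{l<k}(z_k-z_l)^{e(v_k,v_l)}$. Pushing forward along the
flag bundle, we find that the direct image of $h\in H^*(Z_\vv)$ in
$H^*(\HH_\nu)$ is $\pm\kappa\,[\vv,h]$.

The contraction of $X_\nu$ gives $H^*(\HH_\nu)\simeq H^*(\HH_\nu^0)$.
This cohomology is pure, because $\HH_\nu$ is smooth and $\HH_\nu^0$ is
projective. Every nilpotent representation has a flag of the above
kind, so $\bigsqcup_\vv Z_\vv\to\HH_\nu^0$ is surjective. For a
surjection from a smooth projective variety, the kernel of the
pull-back on $H^k$ is the part of weight less than $k$
\cite[8.2.5]{D}. Hence the pull-back is injective in our case, and the
push-forward in homology is surjective.

The image of the intersection map is therefore the image of
$\kappa J_\nu$. By \eqref{integral}, $\kappa F$ vanishes in cohomology
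if and only if $F\in K_\nu$. A polynomial $F$ of degree $d$ gives a
class of shifted degree
$2d+2w'\cdot\nu-D_\nu=2d+u\cdot\nu+\nu\cdot\nu-e(\nu,\nu)$.
\end{proof}

\subsection{Slices}
Fix $\Sigma\subset\Gamma_0$, and let $X_\nu^\Sigma$ be the quotient of
$\mathbf E_\nu$ for the character $\prod_{v\notin\Sigma}\det_v$. A
triple is semistable for this character if the subrepresentation
generated by $\ii(W)$ contains $V_v$ for all $v\notin\Sigma$. The map
$\pi$ factors into projective maps
$$
\HH_\nu\xrightarrow{\ \rho\ }X_\nu^\Sigma\xrightarrow{\ \tau\ }X_\nu .
$$
For $\Sigma=\Gamma_0$ we have $\rho=\pi$.

A point of $X_\nu^\Sigma$ is a direct sum $S\oplus T$. Here $S$ is a
stable triple of some content $\mu$, and $T$ is a semisimple
representation of $\Gamma$ supported on $\Sigma$. Let
$U_\mu\subset X_\mu^\Sigma$ be the smooth open set of stable triples.
Let $X_\eta^\circ$ be the variety of semisimple representations of
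$\Gamma$ of content $\eta$. For $\mu+\eta=\nu$ with $\eta$ supported on
$\Sigma$, the direct sum map
$$
\sigma:X_\mu^\Sigma\times X^\circ_\eta\to X^\Sigma_\nu
$$
is proper with finite fibers. It identifies the strata of
$X_\nu^\Sigma$ by representation type with the products
$U_\mu\times O$, where $O$ is a stratum of $X_\eta^\circ$. Since
$\Gamma$ has no loops, $\{0\}$ is one of the strata $O$. The others are
stable under rescaling and so have positive dimension.

We write $\IC_\mu$ for the intersection cohomology sheaf of
$X_\mu^\Sigma$ if $U_\mu\neq\emptyset$, and put $\IC_\mu=0$ otherwise.
For $\la\in\N[t^{\pm1}]$, the complex $\la\cdot\K$ is a sum of shifts
of $\K$, with $t^k$ standing for $[-k]$.

\begin{prop}\label{slice}
We have
$$
R\rho_*\C[D_\nu]\simeq\mathcal N\oplus\bigoplus_{\mu+\eta=\nu}
\la_\eta(\psi A^{-\mu})\cdot\sigma_*(\IC_\mu\boxtimes\delta_0),
$$
where $\eta$ is supported on $\Sigma$. The complex $\mathcal N$ is a
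sum of shifts of sheaves $\sigma_*(\PP\boxtimes\PP')$, in which
$\PP,\PP'$ are simple perverse sheaves and $\PP'$ has support of
positive dimension.
\end{prop}

\begin{proof}
Let $x=S\oplus T$ have stabilizer $H\subset G_\nu$. By Luna's slice
theorem \cite{Lu,LP,ER}, the map $\rho$ is \'etale locally at $x$ the
map from the quotient of $\Ext^1(x,x)$ by $H$ for the character
$\prod_v\det_v|_H$ to the affine quotient. The $H$--fixed part of
$\Ext^1(x,x)$ splits off as a direct factor and corresponds to the
stratum through $x$. So $R\rho_*\C$ is locally constant along the
strata.

By the decomposition theorem, $R\rho_*\C$ is then a sum of shifted
intersection cohomology sheaves of irreducible local systems on the
strata $U_\mu\times O$. Such a local system is an exterior product.
Since $\sigma$ is finite, its intersection cohomology sheaf has the
form $\sigma_*(\PP\boxtimes\PP')$. The summands with $O\neq\{0\}$ make
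up $\mathcal N$.

Now let $O=\{0\}$. Then $T=\bigoplus_vS_v^{\oplus\eta_v}$, where $S_v$
is the one-dimensional representation at $v$. We have $H=G_\eta$ and
$$
\Ext^1(x,x)=\Ext^1(S,S)\oplus\mathbf E_\eta(\tilde w,\tilde w').
$$
For $v\in\Sigma$ there are no homomorphisms between $S$ and $S_v$, by
stability. So the Euler form gives
\begin{align*}
\tilde w_v&=\dim\Ext^1(S,S_v)=w_v+e(\mu,v)-\mu_v,\\
\tilde w'_v&=\dim\Ext^1(S_v,S)=w'_v+e(v,\mu)-\mu_v .
\end{align*}
By \eqref{uA}, $\tilde w'-\tilde w$ agrees with $u(\psi A^{-\mu})$ on
$\Sigma$. Transversally to $U_\mu$, the map $\rho$ is the map $\pi$ for
the data $(\eta,\tilde w,\tilde w')$. By Proposition \ref{geom}, the
local systems on $U_\mu$ occurring in the decomposition have total
graded rank $\la_\eta(\psi A^{-\mu})$.

It remains to see that they are trivial. Their sum is the image of the
map from the $!$--restriction of $R\rho_*\C$ to $U_\mu$ to its
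$*$--restriction, taken on cohomology sheaves. Its fiber at $x$ is the
image of the intersection map in $H^*(\rho^{-1}(x))$. By Proposition
\ref{geom}, this image consists of tautological classes of the slice.
As a representation of $H$, the space $V_v$ is the sum of $\C^{\eta_v}$
and a trivial representation. So these classes are restrictions of
tautological classes of $\HH_\nu$, and the monodromy fixes them.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (1) follows from Propositions \ref{alg} and \ref{geom}, since
$\K_\nu$ is Verdier self-dual.

For part (3), apply $[R\tau_*(\cdot)]_0$ to Proposition \ref{slice}.
The map $\tau$ commutes with direct sums. By \eqref{mult}, a summand
$\sigma_*(\PP\boxtimes\PP')$ contributes $[R\tau_*\PP]_0\,[\PP']_0$.
This is zero for the summands of $\mathcal N$. We obtain (3) with
$r_\mu=[R\tau_*\IC_\mu]_0$.

For part (2), take $\Sigma=\Gamma_0$. Write $\psi_1,\psi_2$ for
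$\psi,\psi'$, choose framings $W_k,W'_k$ for $\psi_k$, and use
$W_1\oplus W_2$ and $W_1'\oplus W'_2$ for $\psi_1\psi_2$. Let
$\C^\times$ act by rescaling $W_1$ and $W'_1$. A fixed cyclic triple is
graded, and it is generated by $W_1\oplus W_2$. Hence the fixed locus
in $\HH_\nu$ is the disjoint union of the products
$\HH_{\nu_1}\times\HH_{\nu_2}$ with $\nu_1+\nu_2=\nu$. The normal bundle
of such a product has two weight components. One consists of maps from
the first summand to the second, and the other of maps in the opposite
direction. Their ranks are
\begin{align*}
d^+&=e(\nu_1,\nu_2)+w_1\cdot\nu_2+\nu_1\cdot w'_2-\nu_1\cdot\nu_2,\\
d^-&=e(\nu_2,\nu_1)+w_2\cdot\nu_1+\nu_2\cdot w'_1-\nu_1\cdot\nu_2 .
\end{align*}
We choose the sign of the action so that the first component is
attracting. By \eqref{form},
$d^+-d^-=\langle\psi_1\A^{-\nu_1},\psi_2\A^{-\nu_2}\rangle$.

Let $j:X_\nu^+\to X_\nu$ be the inclusion of the closed set of points
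that have a limit. Let $p$ be the limit map from $X_\nu^+$ to the fixed
locus, and put $\Theta=Rp_!\,j^*$. We compute $[\Theta\K_\nu]_0$ in two
ways.

Since $\pi$ is proper, $\pi^{-1}(X_\nu^+)$ is the union of the
attracting sets of the fixed components. These sets are affine bundles
of rank $d^+$, and they can be ordered so that the partial unions are
closed \cite{BB}. By base change, $\Theta\K_\nu$ is an iterated
extension of the complexes
$$
\sigma_*(\K_{\nu_1}\boxtimes\K_{\nu_2})[d^--d^+],
$$
where $\sigma$ is again a direct sum map. With their natural Tate
twists, all of these are pure of the same weight \cite{BBD,S}. So the
connecting maps on perverse cohomology vanish. By \eqref{mult} and
Proposition \ref{geom},
\begin{equation}\label{first}
[\Theta\K_\nu]_0=\sum_{\nu_1+\nu_2=\nu}t^{\,d^+-d^-}
\la_{\nu_1}(\psi_1)\,\la_{\nu_2}(\psi_2).
\end{equation}
This is the coefficient of $\psi_1\psi_2\A^{-\nu}$ in
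$L_t(\psi_1)*L_t(\psi_2)$.

Next we use Proposition \ref{slice}. The functor $\Theta$ commutes with
direct images under finite equivariant maps, and $\C^\times$ acts
trivially on $X_\eta^\circ$. Therefore
$$
[\Theta\sigma_*(\PP\boxtimes\PP')]_0=[\Theta\PP]_0\,[\PP']_0 ,
$$
and $\mathcal N$ contributes nothing. This gives
\begin{equation}\label{second}
[\Theta\K_\nu]_0=\sum_{\mu+\eta=\nu}[\Theta\IC_\mu]_0\;
\la_\eta(\psi_1\psi_2A^{-\mu}).
\end{equation}
Comparing \eqref{first} with \eqref{second} proves (2), with
$n_\mu=[\Theta\IC_\mu]_0$.

We turn to part (4). For $\psi^+$ we may take $w=0$. Then $\HH_\nu$ is
empty for $\nu\ne0$, so $L_t(\psi^+)=\psi^+$.

Here a stable triple is simple. If its content is non-zero, it is
cyclic and has $\jj\neq0$, so one of the maps $\jj B\cdots B\ii$ is
non-zero. In particular, if $w'=0$ then $\IC_\mu=0$ for all $\mu\neq0$.
By (2) we get $L_t(\psi_1)*L_t(\psi_2)=L_t(\psi_1\psi_2)$ whenever
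$\psi_1$ and $\psi_2$ have no zeros in $\C^\times$. This proves the
formula for $L_t(\psi^-)$.

Finally, take $\psi_1=\psi^+$ and $\psi_2=\psi^-$, with $w_1=0$ and
$w'_2=0$. Every map $\jj B\cdots B\ii$ now goes from $W_2$ to $W_1'$,
which is the repelling direction. So $X_\mu^+$ is the locus where all
these maps vanish, it equals the fixed locus, and $\Theta=j^*$. For
$\mu\neq0$ this locus does not meet $U_\mu$. The restriction of a
simple perverse sheaf to a proper closed subset of its support lies in
strictly negative perverse degrees. Hence
$P_\mu=[j^*\IC_\mu]_0\in t^{-1}\N[t^{-1}]$. \qed

\section{Combinatorics of $(q,t)$--characters}

\subsection{Integrable modules}
From now on $q$ is not a root of unity, unless we say otherwise.
Different $q^\Z$--orbits of spectral parameters lie in different
components of $\Gamma$. So we work with $q^\Z$, and write $Y_{i,p}$,
$A_{i,p}$, $\Psi_{i,p}$ and $(i,p)$ when the parameter is $q^p$. We
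have
\begin{equation}\label{AY}
A_{j,s}^{-1}=Y_{j,s-d_j}^{-1}Y_{j,s+d_j}^{-1}\prod_{k\neq j}\;
\prod_{r=1}^{-c_{kj}}Y_{k,\,s+b_{kj}+(2r-1)d_k}.
\end{equation}
All $\ell$--weights in this subsection and the next, apart from the
factors $\psi^\pm$, are Laurent monomials in the $Y_{i,p}$. We call
$\xi$ \emph{$j$--dominant} if no $Y_{j,p}$ has a negative exponent in
$\bar\xi$, and \emph{dominant} if this holds for all $j$.

Put $L^j_t=L_t^{\{j\}\times\C^\times}$. A \emph{$j$--string} of a
series is the sum of its terms with prescribed exponents of all
$\A_{k,s}$, $k\neq j$. We use two known facts. First, for $\g=\sw_2$
the module $L(\bar\xi)$ is finite-dimensional if and only if $\xi$ is
dominant \cite{CP}. Thus $L_t^j(\xi)$ is a finite sum exactly when
$\xi$ is $j$--dominant. Second, for any $\g$ and any dominant $m$ the
module $L(m)$ is integrable \cite{H3}. Its weight spaces are
finite-dimensional, so all strings of $L_t(m)$ are finite. Together
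with Theorem \ref{main},(3), these facts give the following.

\begin{lem}\label{strings}
For dominant $m$, every $j$--string of $L_t(m)$ is a finite combination
of series $L_t^j(\xi)$ with $\xi$ $j$--dominant. The coefficients lie
in $\N[t^{\pm1}]$.
\end{lem}

For a dominant $m=Y_{i_1,p_1}\cdots Y_{i_n,p_n}$, written so that
$p_1\geq\cdots\geq p_n$, set
$$
M_t(m)=L_t(Y_{i_1,p_1})*\cdots*L_t(Y_{i_n,p_n}).
$$
Let $M_t^j$ be the same construction for the subdiagram $\{j\}$. Its
factors are the binomials $Y_{j,p}(1+\A^{-1}_{j,p+d_j})$. Following
\cite{Na,H1}, let $\mathfrak K_j$ be the set of series whose
$j$--strings are finite $\Z[t^{\pm1}]$--combinations of the
$M^j_t(\xi)$ with $\xi$ $j$--dominant. This is the $t$--analog of the
kernel of the $j$th screening operator of \cite{FR}.

\begin{thm}\label{int}
Suppose that $|b_{ij}|\leq d_i+d_j$ for all $i\neq j$.

\smallskip
\noindent{\rm(1)} For every dominant $m$,
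$$
M_t(m)=L_t(m)+\sum_{\mu\neq0}P'_\mu\,L_t(m\A^{-\mu}),\qquad
P'_\mu\in t^{-1}\N[t^{-1}],
$$
and $P'_\mu=0$ unless $m\A^{-\mu}$ is dominant.

\smallskip
\noindent{\rm(2)} If all the inequalities are strict, then
$L_t(Y_{i,p})$ is the unique series below $Y_{i,p}$ that lies in
$\bigcap_j\mathfrak K_j$ and has $Y_{i,p}$, with coefficient $1$, as
its only dominant term.
\end{thm}

The strict inequality says that one of $c_{ij},c_{ji}$ is $0$ or $-1$.
Equality means that $c_{ij}=c_{ji}=-2$. So (1) covers all finite and
affine Cartan matrices, and (2) covers all of them except $A_1^{(1)}$.

\subsection{Proof of Theorem \ref{int}}
Fix $(i,p)$, and call a vertex $(j,s)$ \emph{good} if $s\geq p+d_j$.

\begin{lem}\label{support}
If $\la_\nu(Y_{i,p})\neq0$, then $\nu$ is supported on good vertices.
\end{lem}

\begin{proof}
By \eqref{AY} and the hypothesis, $A_v$ involves only variables
$Y_{k,s}$ with $s\geq p$ when $v$ is good. Let $\nu$ be a
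counterexample with $|\nu|$ minimal. By Proposition \ref{alg},
$\nu=\nu'+v$ with $\la_{\nu'}\neq0$. So $\nu'$ is supported on good
vertices, and $v=(j,s)$ is not good. Then $Y_{j,s-d_j}$ has exponent
$-1$ in $Y_{i,p}A^{-\nu}$.

By Lemma \ref{strings}, $Y_{i,p}\A^{-\nu}$ occurs in $L_t^j(\xi)$ for
some $j$--dominant term $\xi=Y_{i,p}\A^{-\mu}$ of $L_t(Y_{i,p})$.
Necessarily $|\mu|<|\nu|$. So $\mu$ is supported on good vertices, and
$\bar\xi$ involves only variables $Y_{k,s'}$ with $s'\geq p$. By
Theorem \ref{main},(2) for $\sw_2$, every term of $L_t^j(\xi)$ occurs
in $M_t^j(\xi)$. Hence $\nu-\mu$ is also supported on good vertices,
which is a contradiction.
\end{proof}

Write $f\preceq f'$ if $f'-f$ is a possibly infinite combination of the
$L_t(\xi)$ with coefficients in $\N[t^{\pm1}]$. By Theorem
\ref{main},(2) and \eqref{shift}, this relation is preserved when we
multiply on either side by a series $f''\succeq0$.

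Factor $Y_{i_k,p_k}=\psi_k^+\psi_k^-$ with
$\psi_k^-=\Psi^{-1}_{i_k,p_k+d_{i_k}}$, and put
$\psi^\pm=\prod_k\psi_k^\pm$. We claim that
\begin{equation}\label{dom}
0\preceq M_t(m)\preceq\psi^+*L_t(\psi^-).
\end{equation}
The first inequality is clear, and we prove the second by induction on
$n$. Put $Y=Y_{i_1,p_1}$ and $\theta^\pm=\prod_{k>1}\psi_k^\pm$. The
zeros of $\theta^+$ are at the vertices $(i_k,p_k-d_{i_k})$, and none
of these is good for $p=p_1$. By Lemma \ref{support} and \eqref{form},
$\theta^+$ commutes with $L_t(Y)$. Using the induction hypothesis and
Theorem \ref{main},(4), we get
\begin{align*}
M_t(m)&\preceq L_t(Y)*\theta^+*L_t(\theta^-)
=\theta^+*L_t(Y)*L_t(\theta^-)\\
&\preceq\theta^+*\psi_1^+*L_t(\psi_1^-)*L_t(\theta^-)
=\psi^+*L_t(\psi^-).
\end{align*}
This proves \eqref{dom}. It shows that $0\leq P'_\mu\leq P_\mu$
coefficientwise, so $P'_\mu\in t^{-1}\N[t^{-1}]$.

The strings of $M_t(m)$ are finite, because those of its factors are.
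If $P'_\mu\neq0$, then by positivity $L_t^j(m\A^{-\mu})$ is finite for
every $j$, and so $m\A^{-\mu}$ is dominant. This proves (1).

Applied to $\sw_2$, part (1) shows that $L_t^j(\xi)$ lies in
$\mathfrak K_j$ when $\xi$ is $j$--dominant. By Lemma \ref{strings},
$L_t(Y_{i,p})\in\mathfrak K_j$ for all $j$.

Now suppose that the inequalities are strict, and let $\nu\neq0$
satisfy $\la_\nu(Y_{i,p})\neq0$. We use the right-negativity argument
of \cite{FM}. Choose $(j,s)$ in the support of $\nu$ with $s+d_j$
maximal. For $(k,s')$ in the support with $k\neq j$, the variables
$Y_{j,s''}$ that occur in $A_{k,s'}^{-1}$ satisfy
$$
s''\leq s'+|b_{jk}|-d_j<s'+d_k\leq s+d_j .
$$
Also $s+d_j>p$ by Lemma \ref{support}. So $Y_{j,s+d_j}$ has a negative
exponent in $Y_{i,p}A^{-\nu}$, and $Y_{i,p}$ is the only dominant term
of $L_t(Y_{i,p})$.

Finally, in a non-zero element of $\bigcap_j\mathfrak K_j$, a term with
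$|\nu|$ minimal is $j$--dominant for every $j$. Applying this to the
difference of two series as in (2) gives uniqueness. \qed

\subsection{The algorithm}

\begin{cor}\label{full}
Suppose that $q$ is not a root of unity, and that for all $i\neq j$ one
of $c_{ij},c_{ji}$ is $0$ or $-1$. Then for every $\ell$--weight $\psi$
the $q$--character of $L(\psi)$ is computed recursively from the Cartan
matrix. For dominant $m$, the series $L_t(m)$ is the only bar-invariant
series in
$$
M_t(m)+\sum_{\mu\ne0,\ m\A^{-\mu}\ \mathrm{dominant}}
t^{-1}\Z[t^{-1}]\,M_t(m\A^{-\mu}).
$$
\end{cor}

\begin{proof}
In an element of $\mathfrak K_j$, the coefficient of a monomial that is
not $j$--dominant is determined by the coefficients with smaller
$|\nu|$. So Theorem \ref{int},(2) computes the series $L_t(Y_{i,p})$;
this is the $t$--analog of the Frenkel--Mukhin algorithm. The
characterization of $L_t(m)$ follows from Theorem \ref{int},(1), as in
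the proof of Corollary \ref{KL}.

The coefficient $\la_\nu(\psi)$ depends only on the restriction of
$u(\psi)$ to the support of $\nu$. Hence, for $k$ large,
$$
\la_\nu(\Psi_{i,p+d_i}^{-1})=
\la_\nu(Y_{i,p}Y_{i,p-2d_i}\cdots Y_{i,p-2kd_i}).
$$
This computes the prefundamental series, and Corollary \ref{KL} gives
all the others.
\end{proof}

In finite type the two characterizations above are the definitions of
the fundamental and the irreducible $(q,t)$--characters in \cite{H1}.
So Corollary \ref{full} contains Hernandez's conjecture.

\subsection{Examples}
Let $\g=\sw_2$. Then $\Gamma$ has arrows $s\to s-2$. For a single
framing at $0$, every non-empty $\HH_\nu$ is a point, so
$$
L_t(\Psi_0^{-1})=\Psi_0^{-1}\bigl(1+\A_0^{-1}+\A_0^{-1}\A_{-2}^{-1}
+\cdots\bigr).
$$
For $\psi=\Psi_{-2}\Psi_0^{-1}$ we find
$$
E_t(\psi)=\psi\,(1+\A_0^{-1})+t^{-1}\psi\A_0^{-1}\A_{-2}^{-1}
\bigl(1+\A_{-4}^{-1}+\A_{-4}^{-1}\A_{-6}^{-1}+\cdots\bigr).
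$$
The first summand is $L_t(\psi)$, the character of the two-dimensional
module. The second is $t^{-1}L_t(\psi\A_0^{-1}\A_{-2}^{-1})$.

Now let $q^2$ have finite order $r\geq2$. The components of $\Gamma$
become cycles of length $r$. For a single framing, a non-empty
$\HH_\nu$ with $|\nu|=kr+l$, $0\leq l<r$, is an affine space of
dimension $k$, and $\pi$ is an isomorphism. So $[\K_\nu]_0=0$ for
$k>0$, and the prefundamental series stops after $r$ terms.

\begin{rem}
Theorem \ref{int},(2) does not hold for all Cartan matrices. Take
$c_{12}=c_{21}=-3$ and $d_1=d_2=1$. Applying Lemma \ref{strings} with
$j=1,2,1$ in turn, we see that $L_t(Y_{1,0})$ contains a term of
$\ell$--weight
$$
Y_{1,0}A_{1,1}^{-1}A_{2,4}^{-1}A_{2,2}^{-1}A_{1,5}^{-1}
=Y_{1,0}Y_{1,2}Y_{1,4}Y_{2,-1}Y_{2,7},
$$
which is dominant. We have not decided whether Theorem \ref{int},(1)
holds for such matrices. Theorem \ref{main} and Corollary \ref{KL}
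apply to them without change.
\end{rem}

\end{document}
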